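\documentclass[letterpaper,leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\pq}{\preccurlyeq}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nm}[1]{\Vert#1\Vert}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\tn}[1]{[\![#1]\!]}
\newcommand{\xe}{\xi_\eta}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\bF}{\bar F}
\newcommand{\bT}{\bar T}
\newcommand{\bP}{\bar P}
\newcommand{\Fs}{F^\sharp}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cU}{\mathcal{U}}
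\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1.}\ }

\begin{document}

\title[Unsteady Ghost Effect]{Unsteady Ghost Effect from Boltzmann Theory:\\
Global Validity and Stability in Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limit $\e\to0$ of the hard-sphere Boltzmann equation
\[
\e\p_tF+v\cdot\nabla_xF=\e^{-1}Q(F,F)
\]
in a smooth bounded domain of $\R^3$, not necessarily convex, with diffuse reflection at a wall temperature $T_w(t,x)$. The variations of the wall temperature and of the initial temperature are small, but independent of $\e$. For well-prepared data we prove that the solution is global and that, in $L^2$ and uniformly for $0\le t<\infty$,
\[
F=\frac{\rho}{(2\pi T)^{3/2}}\,\ue^{-|v|^2/2T}+O(\e^{1/2}),\qquad
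\int_{\R^3}vF\,dv=\e\rho u+O(\e^{3/2}),
\]
where $(\rho,u,T)$ solves the time-dependent ghost-effect system with thermal stress and thermal creep. We also prove that the steady solutions of Esposito, Guo, Marra and Wu are exponentially stable at a rate independent of $\e$, and that they attract solutions which start at a distance independent of $\e$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that the temperature of a dilute gas varies by an amount which does not shrink with the Knudsen number $\e$. Creep along the wall and thermal stress in the bulk then drive a flow of order $\e$. On the diffusive time scale this flow carries heat at the same order as conduction. It vanishes in the limit and still changes the limiting temperature. This is Sone's ghost effect \cite{Sone}. The limit equations were derived formally in \cite{KGF,Sone} for steady flows and in \cite{DEL,Bob,BLUY} for unsteady ones. Their local well-posedness without boundaries is proved in \cite{LST}.

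The steady limit in a general bounded domain was justified by Esposito, Guo, Marra and Wu, who construct the expansion in \cite{EGMW1} and estimate the remainder in \cite{EGMW2}. Their work leaves two questions. Do the time-dependent ghost-effect equations describe a gas in a container? Is the steady ghost state stable, and does the gas reach it?

The only rigorous unsteady limit of this kind known to us is the one-dimensional result on the line in \cite{HWWY}. In bounded domains, non-isothermal steady states are known to be stable for fixed $\e$ \cite{EGKM1}, for wall temperature variations $O(\e)$ \cite{EGKM2}, and, under Maxwell reflection, for variations $O(\e^{12})$ \cite{Med}. The unsteady diffusive limits in \cite{EGKM2,OW} also concern $O(\e)$ perturbations of a global Maxwellian, where the ghost effect is absent. For the compressible Navier--Stokes equations, finite temperature variations are treated locally in time in \cite{Ala} without boundaries, and in \cite{GJJO} with an insulating no-slip wall.

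We answer both questions affirmatively for small temperature variations independent of $\e$, which is the regime of \cite{EGMW1,EGMW2}.

\subsection{Formulation of the Problem}

Let $\Omega\subset\R^3$ be a smooth bounded connected domain with outward normal $n$, and let $Q$ be the symmetric bilinear hard-sphere collision operator. We consider
\begin{equation}\label{B}
\begin{cases}
\e\p_tF+v\cdot\nabla F=\e^{-1}Q(F,F),\qquad F|_{t=0}=F_{\rm in},\\[3pt]
F|_{v\cdot n<0}=\mathcal PF:=\dfrac{\ue^{-|v|^2/2T_w}}{2\pi T_w^2}
\displaystyle\int_{v'\cdot n>0}F(v')\,(v'\cdot n)\,dv'\quad\text{on }\p\Omega .
\end{cases}
\end{equation}
Solutions are mild solutions along characteristics. They conserve the mass $\iint F$. The ghost-effect system for $(P,T,u,\mathfrak p)$ is
\begin{equation}\label{G}
\begin{cases}
\rho T=P(t),\qquad \p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)+\nabla\mathfrak p=\dv\big(\tau^{(1)}-\tau^{(2)}\big),\\
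\frac32P'+\frac52P\dv u=\dv\big(\kappa_0\sqrt T\,\nabla T\big),
\end{cases}
\end{equation}
with
\begin{equation}\label{GB}
T=T_w,\qquad \rho u=\beta\,T_w^{-1/2}\nabla_{\rm tan}T_w\qquad\text{on }\p\Omega .
\end{equation}
Writing $[\cdot]_0$ for the symmetric traceless part,
\[
\tau^{(1)}=2k_0\sqrt T\,[\nabla u]_0,\qquad
\tau^{(2)}=P^{-1}\big(k_1T[\nabla^2T]_0+k_2[\nabla T\otimes\nabla T]_0\big).
\]
Here $\kappa_0,k_0>0$ and $k_1,k_2$ are the hard-sphere transport constants, and $\beta$ is the creep coefficient in \eqref{milne}. We say that a solution on $[0,t_*)$ has \emph{size} $\delta$ if $\nm{(P-1,T-1,u,\mathfrak p)}_{C^8([0,t_*)\times\overline\Omega)}\le\delta$. Theorem \ref{thm:fluid} provides steady and global solutions of small size.

\subsection{Notation and Convention}

Let $M$ be the standard Gaussian on $\R^3$. Given $(P,T)$, put
\[
\rho=\frac PT,\quad \xi=\frac v{\sqrt T},\quad \mu[P,T]=PT^{-5/2}M(\xi),\quad
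e=\frac{|\xi|^2-5}2,\quad \Theta(T)=\tfrac23\kappa_0T^{3/2}.
\]
For functions of $\xi$ we write $\br f=\int fM\,d\xi$ and $Lf=-2M^{-1}Q(M,Mf)=\nu f-Kf$, where $\nu\simeq1+|\xi|$. Set
\[
\sA_0=\xi e,\qquad \sB_0=[\xi\otimes\xi]_0,\qquad \sA=L^{-1}\sA_0,\qquad \br{\sA_0\otimes\sA}=\kappa_0\,\mathrm{Id}.
\]

The function $d$ is smooth, positive in $\Omega$, and equal to the distance to $\p\Omega$ in a collar $\{d<3d_0\}$. We put $\omega=\nabla d$ and extend $T_w$ to the collar as a constant along normals. The smooth cutoff $\chi:\R\to[0,1]$ equals $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. The mean over $\Omega$ is $\Pi$. The dual of $H^1_0$ is $H^{-1}$, and the dual of $H^1$ is $(H^1)'$.

For distribution functions we use
\[
\nm F_*=\operatorname*{ess\,sup}\ue^{3|v|^2/8}|F|,\qquad
|F|_\pm^2=\int\nu(v)^{\pm1}F^2\ue^{0.51|v|^2}dv,\qquad
\nm F_\pm=\big\Vert|F|_\pm\big\Vert_{L^2(\Omega)} .
\]
For functions of $x$, $\nm\cdot$ is the $L^2(\Omega)$ norm. For functions of $(x,\xi)$, $\nm g^2=\int_\Omega\br{g^2}$ and $\nm g_\nu^2=\int_\Omega\br{\nu g^2}$. All temperatures lie in $[0.99,1.01]$, so $\mu^{-1}\ls\ue^{0.51|v|^2}$. In the other direction, H\"older's inequality gives
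\begin{equation}\label{interp}
\nm{\mu g}_+\ls\nm g_\nu^{0.9}\,\nm{\mu g}_*^{0.1}.
\end{equation}
The constants $C$, $c$ and those in $\ls$ depend only on $\Omega$ and the collision kernel. We write $f\pq h$ if $|f|\le C_\kappa\ue^{\kappa|\xi|^2}h$ for every $\kappa>0$.

\subsection{Main Theorems}

For a solution of \eqref{G}, let $\mu=\mu[P,T]$ and
\begin{equation}\label{F1}
F_1=\frac\mu P\Big(\rho u\cdot v-\sA\cdot\nabla T+\zeta\,(\omega\cdot\nabla T)\,e\Big),
\end{equation}
where $\zeta$ is the temperature-jump coefficient in \eqref{milne}. Let $\cU_\delta(t)$ be the set of functions $F(x,v)$ such that, at time $t$,
\begin{equation}\label{tube}
\nm{F-\mu}_*\le\delta,\qquad
\nm{F-\mu[P_\flat,T_\flat]-\e F_1}_++\e|P_\flat-P|+\e\nm{T_\flat-T}_{H^2}\le\delta\e^{3/2}
\end{equation}
for some constant $P_\flat$ and some $T_\flat\in T+H^2\cap H^1_0$. For small $\e$ this set contains the positive part of $\mu+\e F_1$. Its elements need not be continuous, contain a Knudsen layer, or satisfy the boundary condition.

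\begin{theorem}\label{thm:main}
There is $\delta_0>0$ such that for each $\delta\in(0,\delta_0]$ there is $\e_0>0$ with the following property. Let $(P,T,u,\mathfrak p)$ solve \eqref{G}--\eqref{GB} with size $\delta$ on $[0,t_*)$, where $0<t_*\le\infty$. Let $\e\le\e_0$ and $0\le F_{\rm in}\in\cU_\delta(0)$. Then \eqref{B} has a unique solution on $[0,t_*)$ with $\sup_t\nm{F-M}_*\le C\delta$. It is nonnegative, and
\begin{equation}\label{limit}
\sup_{0\le t<t_*}\Big\{\big\Vert\ue^{|v|^2/5}(F-\mu)\big\Vert_{L^2_{x,v}}
+\Big\Vert\frac1\e\int vF\,dv-\rho u\Big\Vert_{L^2_x}\Big\}\le C\delta\e^{1/2}.
\end{equation}
The constants $\delta_0$, $\e_0$ and $C$ do not depend on $t_*$.
\end{theorem}

Now let $T_w$ be independent of $t$, and let the mass $\cM$ satisfy
\begin{equation}\label{steadydata}
\nm{T_w-1}_{C^{40}}+\big|\cM-|\Omega|\big|\le\delta .
\end{equation}
Denote by $\cU^s_\delta$ the set \eqref{tube} around the steady solution of mass $\cM$ given by Theorem \ref{thm:fluid}(a).

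\begin{theorem}\label{thm:stab}
There are $\delta_*,\lambda>0$ such that the following holds under \eqref{steadydata}, for $\delta\le\delta_*$ and $\e$ sufficiently small.
\begin{itemize}
\item[(a)] The set $\cU^s_{\delta_0}$ contains exactly one steady solution $F_s$ of \eqref{B} with mass $\cM$. It is nonnegative and lies in $\cU^s_{C\delta}$. Every $F_{\rm in}\in\cU^s_{\delta_0}$ of mass $\cM$ gives a global solution, and $\nm{F(t)-F_s}_*\le C\ue^{-\lambda t}$.
\item[(b)] Apply Theorem \ref{thm:main} to a global solution of size $\delta$ from Theorem \ref{thm:fluid}(b), whose wall temperature equals $T_w$ for $t\ge1$. If $F$ has mass $\cM$, then for all $t\ge0$
\begin{equation}\label{attract}
\big\Vert\ue^{|v|^2/5}(F(t)-F_s)\big\Vert_{L^2_{x,v}}
+\frac1\e\Big\Vert\int v\,(F(t)-F_s)\,dv\Big\Vert_{L^2_x}\le C\ue^{-\lambda t}.
\end{equation}
\item[(c)] If the steady solution constructed in \cite{EGMW1,EGMW2} has mass $\cM$, then it equals $F_s$.
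\end{itemize}
\end{theorem}

\begin{remark}
The theorems cover the following experiment, which needs no preparation of the data. Start from $F_{\rm in}=M$, keep $T_w=1$ for $t$ near $0$, and then bring the wall smoothly to a slightly non-uniform temperature independent of $\e$. The gas follows \eqref{G}--\eqref{GB} for all time and settles into the steady ghost state.
\end{remark}

\begin{remark}
The velocity rate in \eqref{limit} is the steady rate of \cite{EGMW2}, and is the $L^2$ size of the Knudsen layer. For $F-\mu$ we obtain $\e^{1/2}$, whereas the steady rate is $\e$. We assume more smoothness than \cite{EGMW2}. We do not treat ill-prepared data or large temperature variations. For the latter, thermoacoustic theory \cite{Rott} predicts that sound waves can grow.
\end{remark}

The main obstacle is the term $\e^{-1}\int s\,m\cdot\nabla T$ in the energy estimate, where $s$ and $m$ are the entropy and the momentum of the remainder. In \cite{EGMW2} the corresponding term is controlled by a steady dual Stokes--Poisson problem, which shows that $m$ is small. In the unsteady problem $m$ contains sound waves, and that argument is not available. We proceed in three steps.

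First, we let the reference Maxwellian move. Its temperature solves a heat equation with source $\e^{-1}m\cdot\nabla T$, which cancels the singular term (Section \ref{sec:rem}). What remains is the work of the pressure against the resulting thermal expansion.

Second, we estimate that work separately below and above the acoustic time frequency $\e^{-1}$ (Lemma \ref{lem:pressure}). Below it the pressure is small. Above it the entropy is small, so the pressure is nearly proportional to the temperature and nearly vanishes at the wall.

Third, we construct a Knudsen layer whose defect is $O(\e^{3/2})$ in $L^2$, with no logarithmic loss (Lemma \ref{lem:layer}). This is the size at which the nonlinear estimates close without differentiating the remainder.

Several tools come from earlier work. The $L^2$--$L^\infty$ method is due to Guo \cite{Guo}, and its use in a stretched domain to \cite{EGKM2}. The test functions in Lemma \ref{lem:macro} adapt those of \cite{EGKM1}. Large velocities are handled as in \cite{GJJ}. Cutting the layer off at grazing angle $\e$ is an idea of \cite{EGMW1,EGMW2}. The grazing singularity and its interaction with curvature are studied in \cite{CLT,WG}.

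\section{Asymptotic Analysis}

We use the following classical facts; see \cite{Gla,Caf,GPS,Guo}. The operator $L$ is self-adjoint in $L^2(M\,d\xi)$, and its null space is spanned by $1,\xi,e$. If $\mathbf P$ is the projection onto this space and $g_\perp=g-\mathbf Pg$, then $\br{gLg}\gtrsim\br{\nu g_\perp^2}$. For centered Maxwellians $M'$ with parameters in a compact set,
\begin{equation}\label{bil}
\int\frac{Q(F,G)^2}{\nu M'}\,dv\ls\int\frac{\nu F^2}{M'}\,dv\int\frac{\nu G^2}{M'}\,dv,\qquad
\nm{\nu^{-1}Q(F,G)}_*\ls\nm F_*\nm G_* .
\end{equation}
For $0<\kappa\le\frac14$, the kernel of $\ue^{-\kappa|\xi|^2}K\ue^{\kappa|\xi|^2}$ is bounded by $C_\kappa|\xi-\xi'|^{-1}\ue^{-c_\kappa|\xi-\xi'|^2}$. Its $\xi$-gradient obeys the same bound with $|\xi-\xi'|^{-2}$ and a polynomial factor. Hence, for a unit vector $\omega$,
\begin{equation}\label{Kfacts}
f\pq1\ \Longrightarrow\ \nabla_\xi Kf\pq1,\qquad
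f\pq|\xi\cdot\omega|^{-3/4}\ \Longrightarrow\ Kf\pq1 .
\end{equation}
For the second implication, integrate first over the planes normal to $\omega$. Finally, $L^{-1}$ preserves the class of functions whose derivatives of all orders are $\pq1$. The bounds on derivatives follow inductively from $f=\nu^{-1}(Lf+Kf)$, \eqref{Kfacts} and the translation invariance of $Q$.

\subsection{Derivation of Interior Solution}

For $\mu=\mu[P,T]$ with $P$ independent of $x$,
\begin{equation}\label{scal}
2Q(\mu,\mu g)=-PT^{-1/2}\mu Lg,\qquad v\cdot\nabla\mu=T^{-1/2}\mu\,\sA_0\cdot\nabla T .
\end{equation}
For fields $U=(p_1,j,c_1)$ put
\[
I[T,U]=\frac\mu P\Big(p_1+j\cdot v+c_1e-\sA\cdot\nabla T+\zeta(\omega\cdot\nabla T)e\Big).
\]
This does not depend on $P$, and $F_1=I[T,(0,\rho u,0)]$. By \eqref{scal}, $v\cdot\nabla\mu=2Q(\mu,I)$. Direct integration gives
\begin{equation}\label{Imom}
\int vI\,dv=j,\qquad\int v\otimes v\,I\,dv=p_1\,\mathrm{Id},\qquad
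\int v\frac{|v|^2}2I\,dv=\frac52Tj-\nabla\Theta(T).
\end{equation}

\begin{lemma}\label{lem:F2}
For a solution of \eqref{G} there is $F_2$ such that
\[
2Q(\mu,F_2)=\p_t\mu+v\cdot\nabla F_1-Q(F_1,F_1),\qquad \int vF_2\,dv=0,\qquad
\p_t(\rho u)+\dv\int v\otimes v\,F_2\,dv=0 .
\]
If the solution has size $\delta$, then $F_2/\mu$ and its $(t,x)$-derivatives up to order six are $\pq\delta$.
\end{lemma}

\begin{proof}
By \eqref{Imom} and the mass and energy equations, the right-hand side has zero mass, momentum and energy. Inverting $L$ gives a solution $F_2^\perp$ with the same property. Its stress is $[\rho u\otimes u]_0-\tau^{(1)}+\tau^{(2)}$. This is the classical computation which defines $k_0,k_1,k_2$; see \cite{BLUY} and \cite[Section 2.1]{EGMW1}. The term $\p_t\mu$ is isotropic and does not contribute. Take $F_2=F_2^\perp+P^{-1}(\mathfrak p+\rho|u|^2/3)\mu$.
\end{proof}

\subsection{Milne Problem}

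Let $\omega$ be a unit vector and $\xe=\xi\cdot\omega$. For incoming data $\pq1$, the half-space equation $\xe\p_\eta\Phi+L\Phi=0$, $\eta>0$, has a unique bounded solution with $\br{\xe\Phi}=0$. It tends to an element of the null space of $L$, with error $\pq\ue^{-c\eta}$; see \cite{BCN,GP} and \cite[Theorem 2.6]{EGMW1}. Apply this to the data $\sA$ and subtract the limit. By invariance under the orthogonal group, we obtain constants $\beta,\zeta,\zeta'$ and a vector-valued solution $\Phi(\eta,\xi;\omega)\pq\ue^{-c\eta}$ with
\begin{equation}\label{milne}
\Phi|_{\eta=0,\,\xe>0}=\Phi_{\rm in}:=\sA-\beta(\xi-\xe\omega)-(\zeta e+\zeta')\omega,\qquad
\br{\xi\otimes\Phi}=\phi(\eta)(\mathrm{Id}-\omega\otimes\omega)
\end{equation}
for a scalar function $\phi$.

\begin{lemma}\label{lem:milne}
We have $\Phi=a_0J+\Phi_r$, where $J=\mathbf 1_{\xe>0}\,\ue^{-\nu\eta/\xe}$, $|a_0|+|\nabla_\xi a_0|\pq1$, and $\Phi_r$ is continuous with
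\[
\Phi_r\pq\ue^{-c\eta},\qquad|\p_\eta\Phi_r|+|\nabla_\xi\Phi_r|\pq|\xe|^{-1/4}\ue^{-c\eta}.
\]
In particular $|\phi|+|\eta\phi'|\ls\ue^{-c\eta}$.
\end{lemma}

\begin{proof}
Let $H=K\Phi$, extended by $H(0,\xi)$ for $\eta<0$. Integration along characteristics gives the decomposition with
\[
a_0=\Phi_{\rm in}-\nu^{-1}H(0,\xi),\qquad\Phi_r=\int_0^\infty\ue^{-\nu t}H(\eta-\xe t,\xi)\,dt .
\]
The equation gives $\p_\eta\Phi\pq|\xe|^{-1}\ue^{-c\eta}$. Hence $\Phi(\eta+y)-\Phi(\eta)\pq(y/|\xe|)^{3/4}\ue^{-c\eta}$ for $y>0$. By \eqref{Kfacts},
\[
H(\eta+y)-H(\eta)\pq y^{3/4}\ue^{-c\eta},\qquad\nabla_\xi H\pq\ue^{-c\eta}.
\]
Derivatives of $\Phi_r$ which fall on $\nu$ or on the second argument of $H$ are therefore $\pq\ue^{-c\eta}$. For the others, view $\Phi_r$ as the convolution in $\eta$ of $H$ with the one-sided kernel $|\xe|^{-1}\ue^{-\nu|y|/|\xe|}$. The derivatives of this kernel in $y$, and in $\xe$ at fixed $\nu$, are measures of total mass zero. We may thus subtract $H(\eta)$, and the H\"older bound gives $|\xe|^{-1+3/4}$. The factor $\ue^{-c\eta}$ survives for small $c$, since $\nu\gtrsim|\xe|$.
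\end{proof}

By rotation invariance, derivatives in $\omega$ obey the same bounds as derivatives in $\xi$.

\subsection{Boundary Layer with Curvature Correction}

Assume $\nm{T_w-1}_{C^4}\le\frac1{100}$ and $\frac12\le P\le2$. In this subsection
\[
\eta=\frac{Pd}{\e T_w},\qquad\xi=\frac v{\sqrt{T_w}},\qquad\chi_0=\chi(d/d_0).
\]

\begin{lemma}\label{lem:layer}
There is a vector-valued function $B(P)=B(P;t,x,v)$, supported in the collar, with the following properties.
\begin{itemize}
\item[(i)] $\nm B_*\ls1$ and $|B|_++|\p_PB|_++|\p_tB|_+\ls\ue^{-cd/\e}$.
\item[(ii)] On $\p\Omega$, $B$ is independent of $P$, has zero normal mass flux, and equals $\mu[1,T_w]\Phi_{\rm in}$ for incoming $v$.
\item[(iii)] The defect $\cR(P)=\e v\cdot\nabla B-2Q(\mu[P,T_w],B)$ satisfies $\nm{(1+d/\e)\cR(P)}_-\ls\e^{3/2}$.
\item[(iv)] $\int v\otimes B\,dv=\chi_0T_w^{-1/2}\phi(\eta)(\mathrm{Id}-\omega\otimes\omega)+O_{L^2}(\e^{3/2})$.
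\item[(v)] The field $\chi_0T_w^{-1/2}\phi(\eta)\nabla T_w+\e V$ is divergence free and tangent to $\p\Omega$, where
\[
V=V_1\int_0^\eta\phi+V_2\,\eta\phi(\eta).
\]
Here $V_1,V_2$ are smooth functions of $P$, $x$ and the derivatives of $T_w$ up to order two, and vanish for constant $T_w$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $k=P^{-1}\nabla^2d(v,v)$ and
\[
J^\e=\big(1-\chi(\xe/\e)\big)\Big(1-\frac{\e k\nu\eta^2}{2\xe^3}\Big)J+\chi(\xe/\e)\chi(\eta/\e).
\]
At $\eta=0$, $J^\e$ differs from $J$ only for $-2\e<\xe<0$. Fix $\psi_0\in C_c^\infty(-2,-1)$ with $\br{\xe\psi_0(\xe)}=1$ and define
\[
\Phi^\e=a_0J^\e+\Phi_r+c_\e\,\omega\,\psi_0(\xe)\ue^{-\eta},\qquad B=\chi_0\,\mu[1,T_w]\,\Phi^\e .
\]
By symmetry $\br{\xe a_0(J^\e-J)}|_{\eta=0}$ is a constant multiple of $\omega$. So a constant $c_\e=O(\e^2)$ makes the normal flux vanish at $\eta=0$. This proves (ii).

Regard $J^\e$ as a function of $(\eta,\xe,\nu,k)$. It is $\pq\ue^{-c\eta}$, and so are its derivatives under $\eta\p_\eta$, $\xe\p_{\xe}$, $\p_\nu$ and $\p_k$. Since $|\xe|^{-1/4}$ is locally square integrable, Lemma \ref{lem:milne} gives (i). Moreover
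\begin{equation}\label{JJ}
J^\e-J\pq\e|\xe|^{-3/4}\eta^{-1/4}\ue^{-c\eta}.
\end{equation}
The normal length element is comparable to $\e\,d\eta$, so \eqref{JJ} and \eqref{milne} give (iv).

Up to polynomial factors in $v$ in the error terms,
\[
\e v\cdot\nabla\eta=PT_w^{-1/2}\xe+O(\e)\eta,\qquad\e v\cdot\nabla\xe=PT_w^{-1/2}\e k+O(\e)\xe .
\]
Also $(\xe\p_\eta+L)\Phi_r=K(a_0J)$. Apart from terms with $|\cdot|_-\ls\e\ue^{-c\eta}$, the defect is therefore
\[
\chi_0T_w^{-1/2}\mu[P,T_w]\Big(a_0(\xe\p_\eta+\e k\p_{\xe}+\nu)J^\e+K\big(a_0(J-J^\e)\big)\Big).
\]
By \eqref{JJ} and \eqref{Kfacts}, the last term in the bracket is $\pq\e\eta^{-1/4}\ue^{-c\eta}$. For the first we use, for $\xe>0$,
\[
(\xe\p_\eta+\nu)J=0,\qquad(\xe\p_\eta+\nu)\Big(\frac{\nu\eta^2}{2\xe^3}J\Big)=\p_{\xe}J .
\]
The terms of first order in $\e$ cancel, and
\[
(\xe\p_\eta+\e k\p_{\xe}+\nu)J^\e\pq
\Big(\frac{\e^2}{\xe^2}\ue^{-c\eta/\xe}\mathbf 1_{\xe>\e}+\ue^{-c\eta/\e}\mathbf 1_{|\xe|<2\e}\Big)\ue^{-c\eta}.
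\]
The right-hand side, multiplied by $1+\eta$, has norm $O(\e)$ in $L^2(d\eta\,d\xe)$. This proves (iii).

For (v), let $W=\e P^{-1}\chi_0T_w^{1/2}\nabla T_w\int_0^\eta\phi$. The field with components $\sum_l\p_l(W_i\omega_l-W_l\omega_i)$ is divergence free. Since $\omega\cdot\nabla T_w=0$, it has the stated form. It is tangent to $\p\Omega$ because $V=0$ there.
\end{proof}

\section{Construction of Expansion}

\subsection{Well-Posedness of Ghost-Effect Equation}

The numbers of derivatives below are not optimized.

\begin{theorem}\label{thm:fluid}
There is $\lambda>0$ such that the following holds for small $\delta$.
\begin{itemize}
\item[(a)] Under \eqref{steadydata}, the problem \eqref{G}--\eqref{GB} has a steady solution of size $C\delta$ with $\int\rho=\cM$. It is a Lipschitz function of $(T_w,\cM)\in C^{40}\times\R$ with values in $C^8$.
\item[(b)] Let $T_w(t,x)$ satisfy \eqref{steadydata} on $[0,\infty)\times\p\Omega$ and be independent of $t$ for $t\ge1$. Suppose that the initial values of $(T,\rho u)$ are compatible in the following sense. They are attained by a triple $(T^0,j^0,\mathfrak p^0)$ on $[0,2]\times\overline\Omega$, with $\nm{(T^0-1,j^0,\mathfrak p^0)}_{C^{39}}\le\delta$, which satisfies \eqref{GB} and solves \eqref{G} up to $O(t^{20})$, with $\rho u=j^0$ and $P=\cM/\int(T^0)^{-1}$. Then there is a global solution of size $C\delta$ with these initial values. Its distance in $C^8(\overline\Omega)$ to the solution in (a) is at most $C\delta\ue^{-\lambda t}$.
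\end{itemize}
\end{theorem}

\begin{proof}
Use $j=\rho u$ as an unknown and set $P=\cM/\int T^{-1}$. Given the mass equation, the energy equation reads
\[
\tfrac52(\rho\p_tT+j\cdot\nabla T)-P'=\Delta\Theta(T).
\]
Let $\mathcal B$ be the right inverse of the divergence given by the steady Stokes problem. It maps functions of mean zero in $H^l$ to $H^{l+1}\cap H^1_0$ for every $l\ge0$ \cite[Chapter IV]{BF}. We seek
\[
T=T^0+\vartheta,\qquad j=j^0+w-\mathcal B(\p_t\rho+\dv j^0),\qquad\mathfrak p=\mathfrak p^0+\mathfrak q,
\]
with $\dv w=0$, $\Pi\mathfrak q=0$, and $\vartheta=0$, $w=0$ on $\p\Omega$. In (a), $(T^0,j^0)$ is a bounded linear extension of the boundary values and $\mathfrak p^0=0$. In (b), we join the given triple to the steady solution during $1\le t\le2$. The mass equation holds identically. The others become
\[
\tfrac52\big(1-\tfrac25\Pi\big)\p_t\vartheta-\kappa_0\Delta\vartheta=f_1+\mathcal N_1(\vartheta,w),\qquad
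\p_tw-k_0\Delta w+\nabla\mathfrak q=\ell\vartheta+f_2+\mathcal N_2(\vartheta,w).
\]
Here $f_1,f_2$ are the defects at $(\vartheta,w)=0$. The linear term $\ell\vartheta$ is a combination of $\nabla\Delta\vartheta$ and of $\p_t$ or $\nabla^2$ applied to $\mathcal B(1-\Pi)\p_t\vartheta$. The maps $\mathcal N_i$ vanish at zero and collect the terms which are at least quadratic in the deviation from the constant state.

For (b), let $\mathcal X^l$ consist of the functions which vanish for $t<0$ and lie in $L^2(\R;H^{2l})\cap H^l(\R;L^2)$ after multiplication by $\ue^{\lambda t}$. By compatibility $(f_1,f_2)$ is $O(\delta)$ in $\mathcal X^{11}\times\mathcal X^{10}$. The operator $1-\frac25\Pi$ is symmetric and positive. For small $\lambda$, energy estimates for time derivatives and elliptic regularity show that the two left-hand sides have inverses $\mathcal X^{11}\to\mathcal X^{12}$ and $\mathcal X^{10}\to\mathcal X^{11}$. The map $\ell$ is bounded from $\mathcal X^{12}$ to $\mathcal X^{10}$, so the triangular linear part is invertible. These spaces are algebras. Hence $(\mathcal N_1,\mathcal N_2)$ has Lipschitz constant $O(\delta)$ from a ball of radius $C\delta$ in $\mathcal X^{12}\times\mathcal X^{11}$ to $\mathcal X^{11}\times\mathcal X^{10}$. The contraction principle and $\mathcal X^{10}\subset\ue^{-\lambda t}C^8$ prove (b). The same contraction in $H^{24}\times H^{22}$, without time derivatives, proves (a).
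\end{proof}

By uniqueness, the solution in (a) is that of \cite[Theorem 1.1]{EGMW1}.

\subsection{Backgrounds}

One stability estimate will serve both for the approximate solution and for the exact steady state. We therefore introduce a class which contains both. Put
\[
\mathcal S(F)=\e\p_tF+v\cdot\nabla F-\e^{-1}Q(F,F),
\]
and for a function $S$ write $(S_0,S_1,S_2)=\int(1,v,\frac12|v|^2)S\,dv$.

\begin{definition}\label{def:bg}
A background of size $\delta$ is a function $\bF\in C_tL^2_{x,v}$ which satisfies the boundary condition in \eqref{B} and has the form
\[
\bF=\bar\mu+\e I[\bT,U]+\e B(\bP)\cdot\nabla\bT+G,\qquad\bar\mu=\mu[\bP,\bT],\quad\bP=\bP(t),\quad U=(p_1,j,c_1).
\]
We require $\bT=T_w$ and $j\cdot n=0$ on $\p\Omega$, and at all times
\begin{gather*}
\nm{T_w-1}_{C^4}+|\bP-1|+|\bP'|+\nm{\bT-1}_{H^3}+\nm{\p_t\bT}_{H^2}+\nm{\p_t^2\bT}\le\delta,\\
\nm U_{H^1}+\e\nm U_{L^\infty}+\nm{\p_tU}\le\delta,\qquad\nm{\p_t\bar\rho+\dv j}_{H^{-1}}\le\e,\qquad
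\e^{-2}\nm G_++\nm G_*\le\delta .
\end{gather*}
Given $r(t)\in H^1_0$ and a mass $\cM$, its defect is
\begin{equation}\label{Y}
Y=\nm{\bar S}_-+\e^{-1}\nm{\bar S_0-\e r}_{(H^1)'}+\e^{-1}\nm{(\bar S_1,\bar S_2)}_{H^{-1}}
+\e\nm r_{H^1}+\e\Big|\cM-\iint\bF\Big|,
\end{equation}
where $\bar S=\mathcal S(\bF)$. The distance of a function $F$ to $\bF$ at a given time is
\[
\dist(F,\bF)=\inf\Big\{\nm{F-\bF-\mu[P_\flat,T_\flat]+\bar\mu}_++\e|P_\flat-\bP|+\e\nm{T_\flat-\bT}_{H^2}\Big\},
\]
over constants $P_\flat$ and functions $T_\flat\in\bT+H^2\cap H^1_0$.
\end{definition}

Hardy's inequality gives
\begin{equation}\label{hardy}
\nm f_{H^{-1}}\ls\e\nm{(1+d/\e)f}.
\end{equation}

\begin{lemma}\label{lem:approx}
For a solution of \eqref{G}--\eqref{GB} of small size $\delta$, there is a background of size $C\delta$ with
\begin{equation}\label{approx}
\bP=P,\qquad\nm{\bT-T}_{H^3}\ls\delta\e,\qquad\nm{\bF-\bar\mu-\e F_1}_+\ls\delta\e^{3/2}.
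\end{equation}
If $|\cM-\int\rho|\ls\delta\e^{1/2}$, then $Y\ls\delta\e^{3/2}$ for a suitable $r$.
\end{lemma}

\begin{proof}
Let $j=\rho u$, $U=(0,j,0)$ and $V_\infty=V_1\int_0^\infty\phi$. For each $t$ solve
\begin{equation}\label{theta1}
\Delta\theta_1-\frac52\dv\frac{\theta_1j}{\Theta'(T)}=\dv\Big(\int v\frac{|v|^2}2F_2\,dv+\frac52TV_\infty\Big),\qquad\theta_1|_{\p\Omega}=0 .
\end{equation}
Since $j$ is small, the solution exists and is $O(\delta)$ in $C^4_{t,x}$. Define $\bT$ and $G$ by
\[
\Theta(\bT)=\Theta(T)+\e\theta_1,\qquad G=\e^2\big(1-\chi(d/\e)\big)F_2+\e^2P^{-1}\mu\,V\cdot v .
\]
The bounds in Definition \ref{def:bg} and \eqref{approx} follow. On $\p\Omega$ we have $G=0$. By \eqref{GB}, \eqref{milne} and Lemma \ref{lem:layer}(ii), $\bF$ has zero normal flux there, and its incoming part is a multiple of $\mu[1,T_w]$. So it satisfies the boundary condition.

The layer contributes to $\bar S$ the linear term
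\begin{equation}\label{Rbar}
\bar\cR=(\e^2\p_t+\e v\cdot\nabla)(B\cdot\nabla\bT)-2Q(\bar\mu,B\cdot\nabla\bT).
\end{equation}
Since $|\bar\mu-\mu[P,T_w]|_+\ls d$, Lemma \ref{lem:layer} gives $\nm{(1+d/\e)\bar\cR}_-\ls\delta\e^{3/2}$. In the rest of $\bar S$, the terms of order $1$ cancel exactly, and the interior terms of order $\e$ cancel by Lemma \ref{lem:F2}. What is left has $|\cdot|_-\ls\delta(\e^2+\e\ue^{-cd/\e})$. Thus $\nm{\bar S}_-\ls\delta\e^{3/2}$.

We compute the moments in conservation form, where collision terms drop out. By \eqref{hardy}, the layer contributes $O(\delta\e^{5/2})$ to $(\bar S_1,\bar S_2)$ in $H^{-1}$. Removing the cutoff from $G$ and replacing $V$ by $V_\infty$ changes the fluxes by $O(\delta\e^{5/2})$ in $L^2$. After this change the interior part of $\bar S_1$ is $O(\delta\e^3)$ by Lemma \ref{lem:F2}. That of $\bar S_2$ is $O(\delta\e^3)$ by \eqref{Imom} and \eqref{theta1}.

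The mass flux of $\bF$ is $\e j+\e\int v\,(B\cdot\nabla\bT)\,dv+\e^2V$, and its normal trace vanishes. We have $(\mathrm{Id}-\omega\otimes\omega)\nabla\bT=\nabla T_w+O(\delta d)$. By Lemma \ref{lem:layer}(iv) and (v), the last two terms of the flux add up to a tangent divergence-free field plus $O_{L^2}(\delta\e^{5/2})$. Hence
\[
\bar S_0=\e^2r_0+O_{(H^1)'}(\delta\e^{5/2}),\qquad r_0=\p_t\Big(\frac{\bar\rho-\rho}\e+\int I[\bT,U]\,dv\Big),\qquad\nm{r_0}_{C^1}\ls\delta .
\]
Take $r=\e(1-\chi(d/\e))r_0$. Then $\nm r_{H^1}\ls\delta\e^{1/2}$ and $\nm{\e^2r_0-\e r}\ls\delta\e^{5/2}$. Finally, $\iint\bF=\int\rho+O(\delta\e)$.
\end{proof}

\section{Remainder Equation}\label{sec:rem}

In Sections \ref{sec:rem} and \ref{sec:est}, $\bF$ is a background of size $\delta$ with $Y\le\delta\e^{3/2}$, and $F$ is a solution of \eqref{B} of mass $\cM$. No sign is assumed. \emph{In these two sections $(P,T)$ denotes the modulated pressure and temperature defined below, and $\mu=\mu[P,T]$.} We fix a small $\delta_1\gg\delta$ and assume $\e\le\delta$.

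\subsection{Modulated Expansion}

Let $T=\bT$ on $\p\Omega$ and $|P-\bP|\le\sqrt\e$. The thickness of the layer depends on $P$. To avoid differentiating its defect in $P$, we interpolate:
\[
\alpha=\frac{P-\bP}{\sqrt\e},\qquad B^\sharp=(1-\alpha)B(\bP)+\alpha B(\bP+\sqrt\e).
\]
Then $|B^\sharp-B(\bP)|_+\ls|P-\bP|\ue^{-cd/\e}$. With $U$ and $G$ unchanged, set
\begin{equation}\label{Fsharp}
\Fs=\mu+\e I[T,U]+\e B^\sharp\cdot\nabla T+G,\qquad F=\Fs+R,\qquad R=\mu g .
\end{equation}
On $\p\Omega$ the gradient of $T-\bT$ is normal. Lemma \ref{lem:layer}(ii) then shows that $\Fs-\bF$, and hence $R$, satisfies the boundary condition. Write
\[
\mathbf Pg=p+b\cdot\xi+ce,\qquad s=\tfrac52c-p,\qquad m=\int vR\,dv=\frac{Pb}{\sqrt T},\qquad\mm=\iint R=\int\rho(p-c).
\]
Let $\tilde m=(1-\e^2\Delta)^{-1}m$, with the Dirichlet condition.

The operator $\Lambda=-(1+\frac23\Pi)\Delta$ on $H^2\cap H^1_0$ is positive and self-adjoint for the inner product $\int f_1(1-\frac25\Pi)f_2$. We have $D(\Lambda^{1/2})=H^1_0$. For $l=1,2,3$ the norm of $D(\Lambda^{l/2})$ is equivalent to that of $H^l$. Put
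\[
\theta=\Theta(T)-\Theta(\bT),\qquad\psi_1=\tfrac52\Lambda^{-1}\p_t\ln\bT,\qquad\theta_0=\theta+(P-\bP)\psi_1 .
\]
We determine $(P,T)$ from
\begin{equation}\label{mod}
\begin{cases}
P'-\bP'=\frac23\Pi\Delta\theta+\mm,\\[2pt]
\frac52\Big(\rho\p_tT-\bar\rho\p_t\bT+j\cdot\nabla(T-\bT)+\e^{-1}\tilde m\cdot\nabla T-Tr\Big)+\Lambda\theta+\e^2\Lambda\p_t\theta_0=0 .
\end{cases}
\end{equation}
With $a=a(P,T)=5P/(2T\Theta'(T))$, the second equation is
\begin{equation}\label{mod2}
(a+\e^2\Lambda)\p_t\theta_0+\Lambda\theta_0=f,
\end{equation}
where
\[
f=a\p_t\big((P-\bP)\psi_1\big)-\big(a(P,T)-a(P,\bT)\big)\p_t\Theta(\bT)
-\tfrac52\big(j\cdot\nabla(T-\bT)+\e^{-1}\tilde m\cdot\nabla T-Tr\big).
\]
Each term of $f$ lies in $H^1_0$; here we use $j\cdot n=0$. As long as $a$ is close to $a(1,1)$ in $W^{1,\infty}$, the map $a+\e^2\Lambda:D(\Lambda^{3/2})\to H^1_0$ is invertible. So, for given $F$, the system \eqref{mod} is a locally Lipschitz ordinary differential equation for $(P,\theta_0)\in\R\times D(\Lambda^{3/2})$. Define
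\begin{gather*}
E_\theta=\e\big(\nm{\theta_0}_{H^2}+\e\nm{\theta_0}_{H^3}+|P-\bP|\big),\qquad E=\nm g+E_\theta,\\
N=\nm{\theta_0}_{H^3}+\nm{\p_t\theta_0}_{H^1}+\e\nm{\p_t\theta_0}_{H^2}+|P-\bP|+|P'-\bP'|,\qquad Z=Y+\e N .
\end{gather*}
We work on a time interval on which
\begin{equation}\label{boot}
E\le\delta_1\e^{3/2},\qquad\nm{F-M}_*\le\delta_1 .
\end{equation}

\begin{lemma}\label{lem:basic}
Under \eqref{boot},
\begin{gather}
\nm{T-1}_{W^{1,\infty}}+\nm{\nabla^2T}_{L^3}+|P'|+\nm{\p_tT}+\e\nm{\p_tT}_{L^\infty}+\nm R_*\ls\delta_1,\label{small}\\
\nm{T-\bT}_{L^\infty}+\nm{\Fs-\bF}_*\ls\e^{-1}E_\theta,\qquad\nm{\Fs-\bF-\mu+\bar\mu}_+\ls E_\theta .\label{close}
\end{gather}
For $h=\theta$ and $h=T-\bT$ we have $\nm h_{H^3}+\nm{\p_th}_{H^1}\ls N$. If $\e^{-3/2}\dist(F_{\rm in},\bF(0))$ is small, the initial values in \eqref{mod} can be chosen so that $E(0)\ls\dist(F_{\rm in},\bF(0))$.
\end{lemma}

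\begin{proof}
Interpolation gives
\[
\nm{\nabla\theta_0}_{L^\infty}+\nm{\nabla^2\theta_0}_{L^3}\ls\nm{\theta_0}_{H^2}^{1/2}\nm{\theta_0}_{H^3}^{1/2}\le\e^{-3/2}E_\theta .
\]
From \eqref{mod} and \eqref{mod2},
\[
|P'-\bP'|+\nm{\p_t\theta_0}+\e^2\nm{\p_t\theta_0}_{H^2}\ls\e^{-1}(E+Y)\ls\delta_1\e^{1/2}.
\]
The inequality $\nm h_{L^\infty}\ls\nm h^{1/4}\nm h_{H^2}^{3/4}$ then bounds $\e\p_t\theta_0$. The remaining bounds follow from the chain rule, \eqref{Fsharp} and Lemma \ref{lem:layer}(i).

For the last claim, take a nearly optimal pair $(P_\flat,T_\flat)$ and apply $(1+\e^2\Lambda)^{-1}$ to the corresponding $\theta_0$. This makes $\e\nm{\theta_0}_{H^3}$ bounded by the original $H^2$ norm, and changes $\theta_0$ in $L^2$ by at most $C\e^2$ times that norm. Then use \eqref{close}.
\end{proof}

\subsection{Source Terms}

The remainder solves
\begin{equation}\label{R}
\e\p_tR+v\cdot\nabla R+\e^{-1}PT^{-1/2}\mu Lg=\mathcal N-S,\qquad S=\mathcal S(\Fs),\quad\mathcal N=\e^{-1}Q\big(2(\Fs-\mu)+R,R\big).
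\end{equation}
We write $h=O_0(Z)$ if $\nm h+\e^{-1}\nm h_{H^{-1}}\ls Z$. We write $h=O_1(Z)$ if this holds with $(H^1)'$ in place of $H^{-1}$. Splitting a test function with $\chi(d/\e)$ shows that
\begin{equation}\label{DN}
h=O_0(Z)\ \Longrightarrow\ \nm h_{(H^1)'}\ls\e^{1/2}Z .
\end{equation}

\begin{lemma}\label{lem:source}
Let $z=\frac52\dv\big((T-\bT)j\big)-(1-\Pi)\Delta\theta$. Then $\nm S_-\ls Z$ and
\begin{equation}\label{moments}
S_1=O_0(Z),\qquad S_2=\e z+\tfrac32\e\mm+O_0(Z),\qquad TS_0-\tilde m\cdot\nabla T=\tfrac25\e z+\e\mm+O_1(Z).
\end{equation}
\end{lemma}

\begin{proof}
\step{Boundary Layer}
Define $\cR^\sharp$ as in \eqref{Rbar}, with $B^\sharp$, $T$ and $\mu$. Since $\mu[P,T_w]$ is linear in $P$,
\begin{align*}
\e v\cdot\nabla B^\sharp-2Q(\mu[P,T_w],B^\sharp)={}&(1-\alpha)\cR(\bP)+\alpha\cR(\bP+\sqrt\e)\\
&+2\alpha(1-\alpha)\sqrt\e\,Q\big(\mu[1,T_w],B(\bP+\sqrt\e)-B(\bP)\big).
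\end{align*}
In the norm of Lemma \ref{lem:layer}(iii), this differs from $\cR(\bP)$ by $O(|\alpha|\e^{3/2})=O(\e|P-\bP|)$. The other terms of $\cR^\sharp$ contain a time derivative with a factor $\e^2$, or $\e\nabla^2T$, or $\mu-\mu[P,T_w]$. The last of these is $O(d)$ and differs from $\bar\mu-\mu[\bP,T_w]$ by $O(dN)$. Using Lemma \ref{lem:layer}(i) and $\nm{T-\bT}_{W^{1,\infty}}\ls N$, we obtain
\begin{equation}\label{layerdiff}
\nm{(1+d/\e)(\cR^\sharp-\bar\cR)}_-\ls\e N .
\end{equation}

\step{Bound for $S$}
Put $\Psi=I[T,U]+B^\sharp\cdot\nabla T$. Since $v\cdot\nabla\mu=2Q(\mu,I)$,
\[
S=\e\p_t\mu+\e^2\p_tI+\e v\cdot\nabla I+\cR^\sharp-\e Q(\Psi,\Psi)-2\e^{-1}Q(\mu+\e\Psi,G)+\mathcal S(G).
\]
Subtract the same formula for $\bar S$. The last term cancels. The first three change by $O(\e N)$, by Lemma \ref{lem:basic} and the bounds on $U$. The function $|\Psi|_+$ is bounded in $L^4_x$, and $\Psi$ changes by $O(N)$ in that norm. Finally, $\mu+\e\Psi$ changes by $O(N)$ in $\nm\cdot_*$, while $\nm G_+\le\e^2$. So \eqref{bil} gives $\nm{S-\bar S}_-\ls\e N$.

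\step{Moments}
By \eqref{layerdiff} and \eqref{hardy}, the layer contributes $O_0(\e N)$ to $S_1-\bar S_1$ and $S_2-\bar S_2$. By \eqref{Imom}, the interior terms contribute nothing to the former. To the latter they contribute
\[
\e\Big(\tfrac32(P'-\bP')+\tfrac52\dv\big((T-\bT)j\big)-\Delta\theta\Big)=\e z+\tfrac32\e\mm .
\]
This proves the first two identities. The mass flux of $\Fs-\bF$ is
\[
\e\int v\,B^\sharp\cdot\nabla(T-\bT)\,dv+\e\alpha\int v\,\big(B(\bP+\sqrt\e)-B(\bP)\big)\cdot\nabla\bT\,dv,
\]
and has zero normal trace. The tangential gradients of $T-\bT$ and $\bT-T_w$ vanish on $\p\Omega$. By Hardy's inequality and Lemma \ref{lem:layer}(iv), the first term is $O_{L^2}(\e^2N)$, and in the second we may replace $\bT$ by $T_w$ with the same error. The field $V$ is Lipschitz in $P$. So by Lemma \ref{lem:layer}(v) the flux is a tangent divergence-free field plus $O_{L^2}(\e^2N)$. The density of $\Fs-\bF-\mu+\bar\mu$ has time derivative $O_{L^2}(\e N)$. Hence
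\[
S_0=\e r+\e\p_t(\rho-\bar\rho)+O_1(Z).
\]
Now $T\p_t(\rho-\bar\rho)=P'-\bP'-(\rho\p_tT-\bar\rho\p_t\bT)-(T-\bT)\p_t\bar\rho$. Inserting \eqref{mod} gives
\[
TS_0-\tilde m\cdot\nabla T=\tfrac25\e z+\e\mm-\e(T-\bT)(\p_t\bar\rho+\dv j)+\tfrac25\e^3\Lambda\p_t\theta_0+O_1(Z).
\]
The third term is $O_1(\e N)$, because multiplication by $T-\bT$ maps $H^1$ to $H^1_0$ with norm $O(N)$. The fourth is $O_{L^2}(\e^2N)$.
\end{proof}

\section{Remainder Estimates}\label{sec:est}

On $\p\Omega$ the incoming value of $g$ is a function $g_\gamma(t,x)$. Define the dissipation by
\[
D^2=\e^{-2}\nm{g_\perp}_\nu^2+\e^{-1}\int_{\p\Omega}\br{(\xi\cdot n)_+(g-g_\gamma)^2}+\mm^2 .
\]
Let $\mathfrak L=-\Delta-\frac13\nabla\dv$ and
\[
\tilde p=(1-\e^2\Delta)^{-1}p,\quad\tilde b=(1+\e^2\mathfrak L)^{-1}b,\quad\tilde c=(1-\e^2\Delta)^{-1}c,\qquad\tilde g=\tilde p+\tilde b\cdot\xi+\tilde ce .
\]
We impose the Neumann condition on $\tilde p$ and the Dirichlet condition on $\tilde b$ and $\tilde c$. Set
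\[
X_p^2=-\int p\Delta\tilde p,\quad X_b^2=\int b\cdot\mathfrak L\tilde b,\quad X_c^2=-\int c\Delta\tilde c,\qquad X^2=X_p^2+X_b^2+X_c^2+D^2 .
\]
Let $\cH$ and $\cH_0$ be $H^1$ and $H^1_0$ with the norm $\nm\varphi_\cH=\nm\varphi+\e\nm{\nabla\varphi}$. This norm controls $\e^{1/2}\nm\varphi_{L^2(\p\Omega)}$. Elliptic regularity gives $\nm{\nabla\tilde p}_\cH+\e^{-1}\nm{p-\tilde p}\ls X_p$, and likewise for $b$ and $c$. The mean of $p$ is controlled through $\mm$. Therefore
\begin{equation}\label{split}
\nm{(\tilde p,\tilde b,\tilde c,\tilde m)}_{H^1}+\e^{-1}\nm{g-\tilde g}_\nu+\e^{-1}\nm{m-\tilde m}\ls X .
\end{equation}
For $\tilde m$ we used that $m=PT^{-1/2}\tilde b+O_{L^2}(\e X)$.

By interpolation and \eqref{boot}, $(\tilde p,\tilde b,\tilde c)$ is $O(\e^{-1/2}\nm g)=O(\delta_1\e)$ in $L^3$ and $O(\e^{-3/2}\nm g)=O(\delta_1)$ in $L^\infty$. The function $|\Fs-\mu|_+$ has the same two bounds. In $\mathcal N$ we pair the $L^3$ bounds with $\tilde g\in L^6$, and the $L^\infty$ bounds, including that of $R$, with $g-\tilde g\in L^2$. By \eqref{bil} and \eqref{split},
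\begin{equation}\label{nonlin}
\nm{\nu^{-1/2}\mu^{-1}\mathcal N}\ls\delta_1X .
\end{equation}

For a small $\lambda>0$ and a time $t$ up to which \eqref{boot} holds, write $\tn h^2=\int_0^t\ue^{2\lambda t'}h(t')^2dt'$ and
\[
\fA=\tn X+\tn Z+\sup_{t'\le t}\ue^{\lambda t'}\nm g,\qquad\fB=\tn{\e N}+\sup_{t'\le t}\ue^{\lambda t'}E_\theta .
\]

\subsection{Macroscopic Estimate}

\begin{lemma}\label{lem:macro}
We have $\tn X\ls\tn D+\tn Z+\sup_{t'\le t}\ue^{\lambda t'}\nm g$.
\end{lemma}

\begin{proof}
Let $\psi(\xi)$ be a polynomial, $\varphi\in H^1$, and $\Xi=D+Z+\delta_1X$. Test \eqref{R} with $\psi\varphi/(\rho\sqrt T)$. Derivatives of $T$ and $P$ give terms $O(\delta_1\nm g\nm\varphi)$ by \eqref{small}. The flux of $g_\perp$ gives $O(\e D\nm{\nabla\varphi})$, and the trace of $g-g_\gamma$ gives $O(\e^{1/2}D\nm\varphi_{L^2(\p\Omega)})$. Hence
\begin{equation}\label{weak}
\int\e\p_t\br{\psi g}\,T^{-1/2}\varphi-\int\br{\xi\psi\,\mathbf Pg}\cdot\nabla\varphi
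+\int_{\p\Omega}g_\gamma\br{\xi\psi}\cdot n\,\varphi=O(\Xi\nm\varphi_\cH).
\end{equation}
The boundary integral vanishes for $\psi=1,|\xi|^2,\sA_0,\sB_0$. For $\psi=\xi$ it vanishes if the vector field $\varphi$ is tangent to $\p\Omega$.

Take $\psi=1$ and $\psi=|\xi|^2$, and note that $\int b\cdot\nabla\varphi=-\int\varphi\dv\tilde b+O(\e X_b\nm{\nabla\varphi})$. This bounds $\e\p_t(p,c)$ in $\cH'$ by $C(X_b+\Xi)$. In the same way $\psi=\xi$ bounds $\e\p_tb$ in $\cH_0'$ by $C(X_p+\Xi)$. The resolvents map $\cH'\to\cH$ and $\cH_0'\to\cH_0$ uniformly in $\e$, so
\begin{equation}\label{dt}
\nm{\e\p_t(\tilde p,\tilde c)}_\cH\ls X_b+\Xi,\qquad\nm{\e\p_t\tilde b}_\cH\ls X_p+\Xi .
\end{equation}

Next take $(\psi,\varphi)=(\sA_0,\nabla\tilde c)$, $(\sB_0,\nabla\tilde b)$ and $(\xi,\nabla\tilde p)$, summing over components. The second term of \eqref{weak} becomes $\frac52X_c^2$, $X_b^2$ and $X_p^2$, respectively. In the first term, move the time derivative onto $T^{-1/2}\varphi$. This produces the derivative of a quantity bounded by $C\nm g^2$. In the first two cases $\br{\psi g}=O_{L^2}(\e D)$. In the third, $\br{\psi g}=\tilde b+O_{L^2}(\e X_b)$, and we integrate the term with $\tilde b$ by parts in $x$. With \eqref{dt} we get
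\[
X_c^2+X_b^2+\mathcal I_1'\ls\Xi(X+\Xi),\qquad X_p^2+\mathcal I_2'\ls X_b^2+\Xi(X+\Xi),\qquad|\mathcal I_i|\ls\nm g^2 .
\]
Add a small multiple of the second inequality to the first, integrate with the weight $\ue^{2\lambda t'}$, and take $\delta_1$ and $\lambda$ small.
\end{proof}

\subsection{Estimate of the Modulation}

\begin{lemma}\label{lem:mod}
We have $\fB\ls E(0)+\tn Y+\delta_1\tn X$.
\end{lemma}

\begin{proof}
Mass conservation gives $\cM-\iint\bF=\mm+\int(\rho-\bar\rho)+O(\e N)$. With the first equation of \eqref{mod}, this yields
\begin{equation}\label{Pbound}
|P-\bP|+|P'-\bP'|\ls\nm{\theta_0}_{H^2}+X+\e^{-1}Y+\e N .
\end{equation}
Let $a_*=a(1,1)$. By \eqref{small}, \eqref{split} and the Sobolev inequality,
\[
\nm{f-(a-a_*)\p_t\theta_0}_{H^1}\ls\delta_1N+\e^{-1}(\delta_1X+Y).
\]
Write \eqref{mod2} with $a_*$ on the left and take the square of its norm in $D(\Lambda^{1/2})$. Denoting the norm of $D(\Lambda^{l/2})$ by $\nm\cdot_{(l)}$, the left-hand side gives
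\[
\nm{(a_*+\e^2\Lambda)\p_t\theta_0}_{(1)}^2+\nm{\theta_0}_{(3)}^2+\frac d{dt}\Big(a_*\nm{\theta_0}_{(2)}^2+\e^2\nm{\theta_0}_{(3)}^2\Big).
\]
By \eqref{Pbound}, the first two terms control $N^2$ up to $X^2+\e^{-2}Y^2$. Multiply by $\e^2\ue^{2\lambda t'}$, integrate, and absorb the terms with a factor $\delta_1$ or $\lambda$. The supremum of $|P-\bP|$ is controlled by $\frac d{dt}|P-\bP|^2\le2N^2$.
\end{proof}

\subsection{Energy Estimate}

\begin{lemma}\label{lem:energy}
For some $c_2>0$,
\[
\frac12\frac d{dt}\nm g^2+c_2D^2\le-\frac25\int\frac{pz}P+C\big(\delta_1X^2+ZX+Z^2+\e^{10}\nm{F-\bF}_*^2\big).
\]
\end{lemma}

\begin{proof}
Multiply \eqref{R} by $g/\rho$ and integrate. Green's formula applies, since $\nm R_*$ is finite and the transport derivative of $R$ has finite $\nm\cdot_-$ norm. We obtain
\begin{multline}\label{enid}
\frac\e2\frac d{dt}\nm g^2+\frac12\int_{\p\Omega}\sqrt T\br{(\xi\cdot n)_+(g-g_\gamma)^2}+\frac1\e\int\frac P{\sqrt T}\br{gLg}\\
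=-\frac12\int\br{g^2(\e\p_t+v\cdot\nabla)\ln(\rho\mu)}+\iint(\mathcal N-S)\frac g\rho .
\end{multline}
The term $\mathcal N$ pairs only with $g_\perp$. So $\mathcal N$, and the pairing of $S$ with $g_\perp$, contribute $O(\e D(\delta_1X+Z))$.

Consider the first term on the right. Its coefficient is $O(\delta_1\nu^3)$. The products $\mathbf Pg\,g_\perp$ give $O(\delta_1\e X^2)$. For $g_\perp^2$, the region $|\xi|\le\e^{-1/2}$ gives $O(\delta_1\e D^2)$. The complement gives $O(\e^{11}\nm R_*^2)$ by the Gaussian weight, and $\nm R_*\ls\nm{F-\bF}_*+N$. For $(\mathbf Pg)^2$, the time derivative gives $O(\delta_1\e X^2)$ by \eqref{small} and \eqref{split}. Finally,
\[
v\cdot\nabla\ln(\rho\mu)=T^{-1/2}(e-1)\,\xi\cdot\nabla T,\qquad\br{\xi(e-1)(\mathbf Pg)^2}=2sb .
\]
The remaining part of the right-hand side of \eqref{enid} is therefore
\[
\frac1P\int\Big(s\,(TS_0-m\cdot\nabla T)-\sqrt T\,b\cdot S_1-c\,S_2\Big).
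\]
Replacing $m$ by $\tilde m$ costs $O(\delta_1\e X^2)$. Now insert \eqref{moments}. By \eqref{split}, the error $O_1(Z)$ paired with $s$, and the errors $O_0(Z)$ paired with $b$ and $c$, give $O(\e ZX)$. The explicit terms add up to
\[
-\frac\e P\int\Big(\tfrac25pz+\mm(p-c)\Big).
\]
Since $\int(p-c)=\mm+O(\delta_1X)$, the last term supplies the dissipation $\mm^2$. Divide by $\e$.
\end{proof}

\subsection{Pressure Estimate}

The direct bound $|\int pz|\ls XN$ is too large by a factor $\e^{-1}$. Integration in time recovers this factor.

\begin{lemma}\label{lem:pressure}
We have $\displaystyle\Big|\int_0^t\ue^{2\lambda t'}\int\frac{pz}P\,dx\,dt'\Big|\ls\fB(\fA+\fB)$.
\end{lemma}

\begin{proof}
\step{Conservation Laws}
Let $q=Pp$ and $\sigma=Ps$. If $\varrho=\int R\,dv$, then $\sigma=\frac32q-\frac52T\varrho$. Take the mass, momentum and energy moments of \eqref{R}. The fluxes of $g_\perp$ are $O_{L^2}(\e D)$. The energy flux through the wall is $O(\e^{1/2}D)$ in $L^2(\p\Omega)$. By \eqref{moments} and \eqref{DN},
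\begin{align}
\e\p_tm+\nabla q&=O_{H^{-1}}\big(\e(X+Z)\big),\label{c1}\\
\tfrac32\e\p_tq+\tfrac52\dv(Tm)&=-\e z+O_{(H^1)'}\big(\e^{1/2}(X+Z)\big),\label{c2}\\
\p_t\sigma&=O_{H^{-1}}(X+Z).\label{c3}
\end{align}
In \eqref{c2} and \eqref{f2} below, $\dv w$ denotes the functional $\varphi\mapsto-\int w\cdot\nabla\varphi$ on $H^1$. To see \eqref{c3}, combine the mass and energy equations:
\[
\e\p_t\sigma=\tfrac52(TS_0-m\cdot\nabla T)-S_2-\tfrac52\e\varrho\,\p_tT+O_{H^{-1}}(\e D).
\]
The terms $\e z$ from \eqref{moments} cancel, and $\nm{\varrho\p_tT}_{H^{-1}}\ls X$ by \eqref{small} and \eqref{split}.

\step{Reduction}
The field $w=(T-\bT)j$ lies in $H^1_0$, with $\nm w_{H^1}+\nm{\p_tw}\ls N$ and $\e\nm w\ls E_\theta$. Test \eqref{c1} with $\ue^{2\lambda t'}P^{-2}w$ and integrate by parts in time. This bounds the contribution of $\dv w$ to $z$ by $C\fA\fB$.

From now on $q,m,\sigma$ and their regularizations are multiplied by $\ue^{\lambda t'}$ and extended by zero outside $[0,t]$. It remains to estimate
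\[
\mathcal J=\int_\R\int_\Omega(q-\Pi q)\Delta\varphi,\qquad\varphi=\ue^{\lambda t'}P^{-2}\theta\ \text{ on }[0,t].
\]
The trace space of $L^2_tH^3\cap H^1_tH^1$ is $H^2$ \cite[Chapter 1]{LM}. Hence $\varphi$ has an extension to $\R$ whose Fourier transform in time satisfies
\[
\mathsf n(\tau):=\nm{\hat\varphi}_{H^3}+\tau_1\nm{\hat\varphi}_{H^1},\qquad\nm{\mathsf n}_{L^2(\R)}\ls\e^{-1}\fB,\qquad\text{where }\tau_1=(1+\tau^2)^{1/2}.
\]
Interpolation and $\nm{\p_n\hat\varphi}_{L^2(\p\Omega)}^2\ls\nm{\hat\varphi}_{H^1}\nm{\hat\varphi}_{H^2}$ give
\begin{equation}\label{phib}
\nm{\Delta\hat\varphi}_{H^{-1}}\ls\tau_1^{-1}\mathsf n,\qquad
\nm{\Delta\hat\varphi}_{(H^1)'}\ls\tau_1^{-3/4}\mathsf n,\qquad
\nm{\Delta\hat\varphi}\ls\tau_1^{-1/2}\mathsf n .
\end{equation}

Below, $\mathsf k(\tau)\ge0$ denotes a function with $\nm{\mathsf k}_{L^2(\R)}\ls\fA$. By Plancherel's theorem, \eqref{split} holds for the Fourier transforms with $\mathsf k$ in place of $X$. The jumps at $t'=0$ and $t'=t$ give terms which are $O_{L^2}(\fA)$ uniformly in $\tau$. Thus
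\begin{align}
i\e\tau\hat m+\nabla\hat q&=O_{H^{-1}}(\e\mathsf k)+O_{L^2}(\e\fA),\label{f1}\\
\tfrac32i\e\tau\hat q+\tfrac52\dv\hat m&=\hat h+O_{L^2}(\e\fA),\label{f2}\\
i\tau\hat\sigma&=O_{H^{-1}}(\mathsf k)+O_{L^2}(\fA).\label{f3}
\end{align}
Since $\nm{T-\bT}_{L^\infty}\ls\e^{1/2}$, we have
\begin{equation}\label{h}
h=-\tfrac52\dv\big((\bT-1)m\big)-\e\,\ue^{\lambda t'}\mathbf 1_{[0,t]}z+h_0,\qquad\nm{\hat h_0}_{(H^1)'}\ls\e^{1/2}\mathsf k .
\end{equation}
Fix a small constant $c_0$.

\step{Low Frequencies}
The map which sends a force to the mean-zero pressure of the steady Dirichlet--Stokes problem is bounded $H^{-1}\to L^2$ and $L^2\to H^1$ \cite[Chapter IV]{BF}. It sends $\nabla\hat q$ to $\hat q-\Pi\hat q$. So \eqref{f1} gives functions of mean zero with
\begin{equation}\label{q12}
\hat q-\Pi\hat q=q_1+q_2,\qquad\nm{q_1}\ls\e\mathsf k,\qquad\nm{q_2}_{H^1}\ls\e|\tau|\nm{\hat m}+\e\fA .
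\end{equation}
Let $1\le|\tau|\le2c_0/\e$ and $y=\nm{\hat m}$. Test \eqref{f1} with the transform of $\tilde m$. This test function has $H^1_0$ norm $O(\mathsf k)$ and $L^2$ norm at most $y$, and it lies within $O(\e\mathsf k)$ of $\hat m$ in $L^2$. We get
\[
\e|\tau|y^2\ls\e^2|\tau|\mathsf ky+\e\mathsf k^2+\e\fA y+\e\mathsf k\nm{q_2}_{H^1}+|(\nabla q_2,\hat m)_{L^2}| .
\]
Testing \eqref{f2} with $q_2$ and using \eqref{q12},
\[
|(\nabla q_2,\hat m)_{L^2}|\ls\nm{q_2}_{H^1}\big(c_0^2y+\e\mathsf k+\e\fA+\nm{\hat h}_{(H^1)'}\big).
\]
For small $c_0$ these inequalities imply
\begin{equation}\label{mlow}
\nm{\hat m}\ls|\tau|^{-1/2}\mathsf k+|\tau|^{-1}\fA+\nm{\hat h}_{(H^1)'} .
\end{equation}

Let $\varpi(\tau)=1+\tau_1^{1/4}\chi(\e\tau/c_0)$. This is a symbol of order $\frac14$, uniformly in $\e$. Away from the origin its kernel is bounded by $C\min(|t'|^{-5/4},|t'|^{-3})$. Extend $\bT$ constantly in time outside $[0,t]$. Since $|\bT-1|+|\p_t\bT|\ls\delta$, Schur's test bounds the commutator of the multiplier $\varpi$ with $\bT$ by $C\delta$ on $L^2_{t,x}$. So the first term of \eqref{h} contributes at most $C\delta\nm{\varpi\hat m}_{L^2_{\tau,x}}$ to the norm of $\varpi\hat h$ in $L^2_\tau(H^1)'$.

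The functions $\e\ue^{\lambda t'}\Delta\theta$ and $\e\ue^{\lambda t'}w$ have extensions of norm $O(\fB)$ in $H^{1/2}(\R;L^2)$. Indicator functions of intervals are uniformly bounded multipliers on $H^{1/4}(\R;L^2)$ \cite[Chapter 1]{LM}. So the second term of \eqref{h} contributes $O(\fB)$. The third contributes $O(\fA)$, since $\varpi\ls\e^{-1/4}$. Outside the range of \eqref{mlow} we have $\varpi\nm{\hat m}\ls\mathsf k$. Absorbing the term with the factor $\delta$ gives
\[
\nm{\varpi\hat m}_{L^2_{\tau,x}}\ls\fA+\fB .
\]
By \eqref{q12} and \eqref{phib}, the frequencies $|\tau|\le c_0/\e$ contribute to $|\mathcal J|$ at most
\[
C\e\int\big(\mathsf k+\varpi\nm{\hat m}+\tau_1^{-3/4}\fA\big)\,\mathsf n\,d\tau\ls(\fA+\fB)\fB .
\]

\step{High Frequencies}
If $\psi\in H^1$ and $\psi=\psi_a+\psi_b$, then for small $l>0$
\begin{equation}\label{interp2}
\nm\psi\ls l\nm\psi_{H^1}+l^{-1}\nm{\psi_a}_{H^{-1}}+\nm{\psi_b}.
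\end{equation}
Indeed, integration along normals gives $\nm\psi^2\ls\int(1-\chi(d/l))|\psi|^2+l^2\nm{\nabla\psi}^2$. The function $(1-\chi(d/l))\psi$ has $H^1_0$ norm $O(\nm\psi_{H^1}+l^{-1}\nm\psi)$. Pair it with $\psi_a+\psi_b$ and use Young's inequality.

Let $|\tau|\ge c_0/\e$. By \eqref{split}, $\hat\sigma$ is the sum of a term $O_{H^1}(\mathsf k)$ and a term $O_{L^2}(\e\mathsf k)$. Apply \eqref{interp2} to the first, with $l=\e^{1/2}$ and the splitting given by \eqref{f3}. Also test \eqref{f2} with the constant $1$, which annihilates the first two terms of \eqref{h}. We find
\[
\nm{\hat\sigma}+|\Pi\hat q|\ls\e^{1/2}\mathsf k+|\tau|^{-1}\fA .
\]
Now $Pp=\frac52Pc-Ps$ and $\tilde c\in H^1_0$. Hence
\[
\hat q-\Pi\hat q=O_{H^1_0}(\mathsf k)+O_{L^2}\big(\e^{1/2}\mathsf k+|\tau|^{-1}\fA\big).
\]
By \eqref{phib}, these frequencies contribute to $|\mathcal J|$ at most
\[
C\int_{|\tau|\ge c_0/\e}\big(|\tau|^{-1}\mathsf k+\e^{1/2}|\tau|^{-1/2}\mathsf k+|\tau|^{-3/2}\fA\big)\,\mathsf n\,d\tau
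\ls\e\fA\nm{\mathsf n}_{L^2}\ls\fA\fB .\qedhere
\]
\end{proof}

\subsection{\texorpdfstring{$L^\infty$}{L-infinity} Estimate}

The next lemma is a variant of the estimates in \cite{Guo,EGKM2}. It does not use \eqref{boot}.

\begin{lemma}\label{lem:inf}
Let $h=h_1+h_2$, with $\nm h_*$ bounded on $[0,t]$, solve
\[
\e\p_th+v\cdot\nabla h-2\e^{-1}Q(M,h)=\e^{-1}H,\qquad h|_{v\cdot n<0}=\mathcal Ph+k .
\]
For $0\le\lambda\le1$ and small $\e$,
\[
\sup_{t'\le t}\ue^{\lambda t'}\nm h_*\ls\nm{h(0)}_*+\sup_{t'\le t}\ue^{\lambda t'}
\Big(\nm{\nu^{-1}H}_*+\nm k_*+\nm{h_1}_*+\e^{-3/2}\nm{h_2}_{L^2_xL^1_v}\Big).
\]
\end{lemma}

\begin{proof}
Call the two sides $\mathcal Y$ and $\mathcal D$. Multiply $h$ by $\ue^{\lambda t'}$ and pass to the variables $(t/\e^2,x/\e)$. The collision frequency becomes $\nu-\lambda\e^2\ge\nu/2$. Let $W=\ue^{3|v|^2/8}$ and $\varrho=\int|h|\,dv$, and let $\mathcal F$ be the supremum of the outgoing flux of $|h|$. The kernel bound for $K$ gives, for every $\gamma>0$,
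\[
W\nu^{-1}|2Q(M,h)+\nu h|\le\gamma\mathcal Y+C_\gamma\varrho .
\]
If $t_b$ is the backward exit time, Duhamel's formula gives
\begin{equation}\label{duh}
W|h|(t,x,v)\ls\mathcal D+\ue^{-\nu t_b/2}\mathcal F+\gamma\mathcal Y
+C_\gamma\int_0^{\min(t,t_b)}\nu\ue^{-\nu t'/2}\varrho(t-t',x-t'v)\,dt' .
\end{equation}
Integrate this against $(1+|v|)W^{-1}dv$. In the last term, the times $t'\le\gamma'$ give $O(C_\gamma\gamma'\mathcal Y)$. For $t'>\gamma'$, bound $h_1$ pointwise. For $h_2$ use the Cauchy--Schwarz inequality and the change of variables $v\mapsto x-t'v$. Together these give $C_{\gamma,\gamma'}\mathcal D$, because the stretching multiplies $L^2_x$ norms by $\e^{-3/2}$.

At an outgoing boundary point, the interior ball condition gives $t_b\gtrsim(v\cdot n)/(\e|v|^2)$. So the integrated coefficient of $\mathcal F$ tends to zero with $\e$. It follows that $\mathcal F\le\gamma\mathcal Y+C_\gamma\mathcal D$ for every $\gamma>0$. At interior points we then obtain the same bound for $\sup\varrho$. Fix a small $\gamma$ in \eqref{duh} and insert these two bounds with a much smaller parameter. This gives $\mathcal Y\le\frac12\mathcal Y+C\mathcal D$.
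\end{proof}

The same representation gives the usual local theory. On a short time interval of length comparable to $\e^2$, the term with $K$ and the boundary-to-boundary term are both small. If $\nm{F_{\rm in}-M}_*+\delta$ is small, the contraction principle and \eqref{bil} give a unique solution there with $\nm{F-M}_*\ls\nm{F_{\rm in}-M}_*+\delta$. It is continuous in time with values in $L^2$, and depends smoothly on $F_{\rm in}$ and $T_w$ in the supremum norms. The standard gain--loss iteration \cite{Guo,EGKM1} shows that $F\ge0$ if $F_{\rm in}\ge0$.

\subsection{Stability of Backgrounds}

\begin{theorem}\label{thm:bg}
There are $\delta_2,\lambda>0$ such that the following holds for $\delta\le\delta_2$ and $\e\le\e_0(\delta)$. Let $\bF$ be a background of size $\delta$ on $[0,t_*)$, and let $F_{\rm in}$ have mass $\cM$. Assume that $Y\le\delta\e^{3/2}$ and
\[
\gamma_0:=\nm{F_{\rm in}-M}_*+\e^{-3/2}\dist(F_{\rm in},\bF(0))\le\delta_2 .
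\]
Then $F$ and the decomposition \eqref{Fsharp} exist on $[0,t_*)$, and
\begin{gather}
\ue^{\lambda t}E(t)+\tn X+\tn{\e N}\ls\dist(F_{\rm in},\bF(0))+\tn Y+\e^5\tn{\nm{F-\bF}_*},\label{est1}\\
\nm{F(t)-M}_*+\e^{-3/2}E(t)\ls\delta+\gamma_0\ue^{-\lambda t},\label{est2}\\
\big\Vert\ue^{|v|^2/5}(F-\bF)\big\Vert_{L^2_{x,v}}+\e^{-1}\Big\Vert\int v\,(F-\bF)\,dv\Big\Vert\ls\e^{-1}E .\label{est3}
\end{gather}
\end{theorem}

\begin{proof}
Choose the initial modulation as in Lemma \ref{lem:basic}, and suppose that \eqref{boot} holds on $[0,t]$. Let $\mathcal D$ be the right-hand side of \eqref{est1}. Integrate Lemma \ref{lem:energy} with the weight $\ue^{2\lambda t'}$ up to each time in $[0,t]$. Lemmas \ref{lem:pressure} and \ref{lem:macro}, together with $\tn Z\le\tn Y+\fB$, give
\[
\fA^2\ls(\mathcal D+\fB)^2+(\mathcal D+\fB)\fA+(\delta_1+\lambda)\fA^2 .
\]
By Lemma \ref{lem:mod}, $\fB\ls\mathcal D+\delta_1\fA$. We fix $\delta_1$ and $\lambda$ small and obtain \eqref{est1}. For small $\e$ this implies the bound on $E$ in \eqref{est2}.

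Apply Lemma \ref{lem:inf} to $h=F-M$, with $H=Q(h,h)$, $k=\mathcal PM-M$, $h_1=\Fs-M$ and $h_2=R$. Here $\nm k_*+\nm{h_1}_*\ls\delta+\e^{-1}E$, and $H$ is absorbed by \eqref{bil} and \eqref{boot}. This completes \eqref{est2}.

If $\delta_2\ll\delta_1$, then \eqref{est2} improves \eqref{boot} by a large factor. The local theory and the continuity of $E$ extend the solution, the modulation and \eqref{boot} to all of $[0,t_*)$. Finally, \eqref{est3} follows from \eqref{close}, since $\mu-\bar\mu$ carries no momentum.
\end{proof}

\section{Proof of the Main Theorems}

In this section $(P,T,u)$ and $\mu$ again refer to the ghost-effect solution. The modulated quantities are written $P^\sharp$, $T^\sharp$, $\mu^\sharp$. We choose $\delta_*\ll\delta_0\ll\delta_2$, and let $\lambda$ be the smaller of the rates in Theorems \ref{thm:fluid} and \ref{thm:bg}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
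Let $\bF$ be the background of Lemma \ref{lem:approx}. By \eqref{tube} and \eqref{approx}, $\gamma_0\ls\delta$ and $|\cM-\int\rho|\ls\delta\e^{1/2}$. Hence Theorem \ref{thm:bg} applies and gives $E\ls\delta\e^{3/2}$. Now \eqref{limit} follows from \eqref{est3} and \eqref{approx}. Uniqueness and nonnegativity follow from the local theory.
\end{proof}

We need one more consequence of Theorem \ref{thm:bg} for this background. Call a time \emph{good} if
\[
E+X+\e N\ls\delta\e^{3/2},\qquad\nm{F-M}_*\ls\delta .
\]
By \eqref{est1} and \eqref{est2}, every interval $[t,t+1]\subset[0,t_*)$ with $\gamma_0\ue^{-\lambda t}\ls\delta$ contains a good time. At such a time \eqref{split} and \eqref{interp} give
\begin{equation}\label{good}
\nm{\mu^\sharp(g-\tilde g)}_+\ls\delta\e^{9/4},\qquad\nm{F-\mu^\sharp-\e F_1}_+\ls\delta\e^{3/2},\qquad F(t)\in\cU_{C\delta}(t).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
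We prove the theorem with the rate $\lambda/4$.

\step{Steady Solutions Are Backgrounds}
Let $F_s\in\cU^s_{\delta_0}$ be any steady solution of mass $\cM$. Apply Theorem \ref{thm:bg} to $F\equiv F_s$ and the steady background of Lemma \ref{lem:approx}. Choose a good time. Then \eqref{good} gives $F_s\in\cU^s_{C\delta}$. Freeze all quantities at this time and put
\begin{gather*}
U_s=U+\e^{-1}P^\sharp\big(\tilde p,(T^\sharp)^{-1/2}\tilde b,\tilde c\big),\\
G_s=G+\mu^\sharp(g-\tilde g)+\e\big(B^\sharp-B(P^\sharp)\big)\cdot\nabla T^\sharp .
\end{gather*}
Then $F_s=\mu^\sharp+\e I[T^\sharp,U_s]+\e B(P^\sharp)\cdot\nabla T^\sharp+G_s$.

By \eqref{split}, \eqref{good} and Lemma \ref{lem:layer}(i), the fields $T^\sharp$, $U_s$ and $G_s$ obey the bounds of Definition \ref{def:bg} with $C\delta$. The flux component $j_s$ of $U_s$ is tangent to $\p\Omega$. The total mass flux of $F_s$ is divergence free. By Lemma \ref{lem:layer}(iv), (v) and Hardy's inequality, the flux of the layer term is divergence free up to $O_{L^2}(\delta\e^2)$. Hence $\nm{\dv j_s}_{H^{-1}}\ls\delta\e$. So $F_s$ is a background of size $C\delta$. With $r=0$ and mass $\cM$, its defect is $Y=0$.

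\step{Attraction and Uniqueness}
Let $F_{\rm in}\in\cU^s_{\delta_0}$ have mass $\cM$. By \eqref{good}, $\dist(F_{\rm in},F_s)\ls\delta_0\e^{3/2}$, so Theorem \ref{thm:bg} applies with $\bF=F_s$. Let $\mathcal Y(t)=\sup_{t'\le t}\ue^{\lambda t'/2}\nm{F-F_s}_*$. Then \eqref{est1} gives
\[
\ue^{\lambda t/2}E(t)\ls\dist(F_{\rm in},F_s)+\e^5\mathcal Y(t).
\]
Apply Lemma \ref{lem:inf} with rate $\lambda/2$ to $h=F-F_s$. Take $H=Q(F+F_s-2M,h)$, $k=0$, $h_1=\Fs-F_s$ and $h_2=R$. The term $H$ and the term $\e^{7/2}\mathcal Y$ are absorbed. We obtain
\begin{equation}\label{decay}
\nm{F(t)-F_s}_*+\e^{-3/2}E(t)\ls\ue^{-\lambda t/2}\big(\e^{-3/2}\dist(F_{\rm in},F_s)+\nm{F_{\rm in}-F_s}_*\big).
\end{equation}
This proves the convergence and the uniqueness in (a).

\step{Existence}
Fix $\e$ and $\cM$. For $0\le\iota\le1$ let $\mathcal T^\iota_t$ be the solution map with wall temperature $1+\iota(T_w-1)$. For $\iota=0$, $(\cM/|\Omega|)M$ is a steady solution. Suppose that for some $\iota$ we have a nonnegative steady solution $F^\iota$ of mass $\cM$ in the corresponding set $\cU^s_{\delta_0}$. By the first step it lies in $\cU^s_{C\delta}$.

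We have $\dist(F,F^\iota)\ls\nm{F-F^\iota}_*$. By \eqref{decay} there is $t_1=t_1(\e)$ such that the derivative of $\mathcal T^\iota_{t_1}$ at $F^\iota$ has norm at most $\frac14$, for $\nm\cdot_*$, on functions of mass zero. By the local theory, the maps $(F,\iota')\mapsto\mathcal T^{\iota'}_tF$, $t\le t_1$, are $C^2$ near $(F^\iota,\iota)$. The size of the neighborhood and the $C^2$ bounds depend only on $\e$. Hence there are $r_\e,h_\e>0$, independent of $\iota$, with the following property. For $|\iota'-\iota|\le h_\e$, the map $\mathcal T^{\iota'}_{t_1}$ is a $\frac12$-contraction of the set of functions of mass $\cM$ within $r_\e$ of $F^\iota$.

Its fixed point $F^{\iota'}$ is within $C_\e h_\e$ of $F^\iota$. It is nonnegative, being the limit of the iterates of $F^\iota$. For $t\le t_1$, $\mathcal T^{\iota'}_tF^{\iota'}$ is also a fixed point, and it lies in the same set if $h_\e$ is small. So it equals $F^{\iota'}$, which is therefore steady. By the Lipschitz dependence in Theorem \ref{thm:fluid}(a), $F^{\iota'}$ belongs to the set $\cU^s_{\delta_0}$ for $\iota'$, after decreasing $h_\e$ once more. We reach $\iota=1$ in finitely many steps. This proves (a).

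\step{Proof of (b)}
Choose a good time $t_\e$ with $0\le t_\e-2\lambda^{-1}|\ln\e|\le1$. The mass $\int\rho$ differs from $\cM$ by $O(\delta\e^{1/2})$. By Theorem \ref{thm:fluid}, the ghost-effect solution at time $t$ is within $C\delta(\ue^{-\lambda t}+\e^{1/2})$ of the steady one with mass $\cM$. For $t\le t_\e$, \eqref{limit} and $F_s\in\cU^s_{C\delta}$ therefore bound the left-hand side of \eqref{attract} by
\[
C(\ue^{-\lambda t}+\e^{1/2})\ls\ue^{-\lambda t/4}.
\]
Moreover $F(t_\e)\in\cU^s_{C\delta}$ by \eqref{good}. Restart at $t_\e$ with the background $F_s$. For $t\ge t_\e$, \eqref{decay} and \eqref{est3} give the bound $C\e^{1/2}\ue^{-\lambda(t-t_\e)/2}\ls\ue^{-\lambda t/4}$.

\step{Proof of (c)}
This is the only step which uses the remainder estimate of \cite{EGMW2}. That estimate is stated in \cite[Theorem 4.4]{EGMW1}. In our notation, the solution constructed there is
\[
F^E=\mu+\sqrt\mu\,(\e f_1+\e^2f_2)+\e\sqrt{\mu[P,T_w]}\,f_1^B+\e\mu g^E,\qquad
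g^E=p^E+b^E\cdot\xi+c^Ee+\frac{2T^2}P\sA\cdot\nabla y+g',
\]
where $\mathbf Pg'=0$ and $y\in H^2\cap H^1_0$. With a constant $\delta'\ge\delta$ which tends to zero with $\delta$,
\begin{multline}\label{EGMW}
\e^{-1}\big(\nm y+\nm{g'}_\nu\big)+\nm{(p^E,b^E,c^E)}_{L^6}+\e^{1/2}\nm{\mu g^E}_*\\
+\e^{-1/2}\Big(\nm{(p^E,b^E)}+\nm y_{H^2}+\Big(\int_{\p\Omega}\br{(\xi\cdot n)_+(g^E-g^E_\gamma)^2}\Big)^{1/2}\Big)\ls\delta' .
\end{multline}
Here $g^E_\gamma=\mu^{-1}\mathcal P(\mu g^E)$. The mass of $F^E$ is $\int\rho+O(\delta'\e)$. By (a) and Theorem \ref{thm:fluid}(a), it suffices to show that $F^E$ satisfies \eqref{tube} with $C\delta'$.

Let $\bF$ be the background of Lemma \ref{lem:approx} for the same steady ghost-effect solution. The first-order terms in \cite{EGMW1} are matched to the boundary condition through the Milne problem. By its uniqueness, they have the same temperature jump as $F_1$, and the layer is that of \eqref{milne} with a cutoff at $|\xe|\ls\e$. Hence $g=(F^E-\bF)/\mu$ satisfies
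\[
g=\e g^E+\e c_3e+O(\delta'\e^2),\qquad c_3\in H^1_0,\quad\nm{c_3}_{H^1}\ls\delta',
\]
where the error is measured in $\nm\cdot_\nu$ and in the boundary norm of \eqref{EGMW}. So $\mathbf Pg$ is $O(\delta'\e)$ in $L^6$, $\nm{g_\perp}_\nu\ls\delta'\e^{3/2}$ and $\nm{\mu g}_*\ls\delta'\e^{1/2}$. By \eqref{bil}, the source $\e^{-1}Q(2(\bF-\mu)+\mu g,\mu g)-\bar S$ in the equation for $\mu g$ is $O(\delta'\e)$ in the norm of \eqref{nonlin}.

Let $c$ be the coefficient of $e$ in $\mathbf Pg$. Repeat the derivation of \eqref{weak} with $\psi=\sA_0$, keeping the term $\sA\cdot\nabla y$. Its flux vanishes by parity, and its collision term is $5T\nabla y$. Since $\nm y\ls\delta'\e$, we obtain for $c_4=c+2Ty$ and all vector fields $\varphi\in H^1$
\[
\Big|\int c_4\dv\varphi\Big|\ls\delta'\e\nm\varphi_\cH .
\]
All resolvents below carry the Dirichlet condition. Taking $\varphi=\nabla\tilde c_4$, where $\tilde c_4=(1-\e^2\Delta)^{-1}c_4$, gives $\nm{\tilde c_4}_{H^1}+\e^{-1}\nm{c_4-\tilde c_4}\ls\delta'\e$. Therefore $c_5=(1-\e\Delta)^{-1}\tilde c_4-2Ty$ lies in $H^2\cap H^1_0$, and
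\[
\nm{c-c_5}\ls\delta'\e^{3/2},\qquad\nm{c_5}_{H^2}\ls\delta'\e^{1/2},\qquad\nm{c_5}\ls\delta'\e .
\]
Take $P_\flat=P$ and $T_\flat=\bT(1+c_5)$. Then $\nm{\mu[P,T_\flat]-\bar\mu-\mu c_5e}_+\ls\delta'\e^{3/2}$. By \eqref{EGMW} and \eqref{interp}, also $\nm{\mu(g-c_5e)}_+\ls\delta'\e^{3/2}$. Together with \eqref{approx}, this is \eqref{tube} with $C\delta'$.
\end{proof}

\end{document}
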